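\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmS}{Spherical maximal theorem}
\newtheorem*{thmDK}{Vector-valued bounds of Deleaval and Kriegler}
\newtheorem*{thmRD}{Refined decoupling}
\newtheorem{pr}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Sharp Fefferman-Stein inequalities for spheres]{The sharp range of the Fefferman-Stein inequalities for the spherical maximal operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spherical maximal operator; vector-valued estimates; dimension free bounds; Fourier extension operator; refined decoupling}
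\subjclass[2020]{42B25; 42B10; 42B20}

\begin{abstract}
We prove that the spherical maximal operator on $\R^d$, $d\ge2$, is bounded on $L^p(\R^d;\ell^q)$ if and only if $p,q>d/(d-1)$ and $p<dq$, and that the bound is then independent of $d$. This settles a question of Deleaval and Kriegler, who expected the last condition to be absent. For $d\ge3$, the proof rests on an $L^2$ estimate for the Fourier extension operator which holds on arbitrary sets once a small proportion of the directions has been removed at each point. We also find the sharp range for Stein's generalized spherical means of order $0<\alpha<1$.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

In 1976, Stein \cite{St} discovered that averages over spheres obey a maximal inequality. Let $d\ge2$, let $\sigma$ be the normalized surface measure on $S=S^{d-1}$, and set, for a continuous function $f$ with compact support,
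\[
A_tf(x)=\int_Sf(x-t\omega)\,d\sigma(\omega),\qquad \M_Sf(x)=\sup_{t>0}|A_tf(x)|.
\]
His result, completed by Bourgain \cite{Bo86} for $d=2$, is the following.

\begin{thmS}
The operator $\M_S$ is bounded on $L^p(\R^d)$ if and only if $p>d/(d-1)$.
\end{thmS}

This theorem is the source of the dimension free bounds for the Hardy-Littlewood maximal operator $\M$ \cite{SSt}. Fefferman and Stein \cite{FS} had shown that $T=\M$ satisfies
\begin{equation}\label{fs}
\biggl\|\Bigl(\sum_n|Tf_n|^q\Bigr)^{\frac1q}\biggr\|_{L^p(\R^d)}\le C\biggl\|\Bigl(\sum_n|f_n|^q\Bigr)^{\frac1q}\biggr\|_{L^p(\R^d)}
\end{equation}
for all $1<p,q<+\infty$, with $C$ independent of the sequence $(f_n)$. Deleaval and Kriegler \cite{DK} proved that $C$ can also be taken independent of $d$. They deduced this from the next result.

\begin{thmDK}
If $d\ge3$ and $d/(d-1)<p,q<d$, then $\M_S$ satisfies \eqref{fs}.
\end{thmDK}

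They expected the optimal range to be $d/(d-1)<p,q<+\infty$ for $d\ge3$, and possibly for $d=2$. Our main theorem determines the optimal range in every dimension. It is smaller than expected.

\begin{thm}\label{main}
Let $d\ge2$ and $1<p,q<+\infty$. The operator $\M_S$ satisfies \eqref{fs} if and only if
\begin{equation}\label{range}
p>\frac d{d-1},\qquad q>\frac d{d-1},\qquad p<dq.
\end{equation}
In that case, the constant can be chosen to depend only on $p$ and $q$.
\end{thm}

The necessity of $p<dq$ is elementary and comes from concentric annuli. It shows in particular that the range $2d/(d-1)<p,q<+\infty$, quoted in \cite{DK} from \cite{Ma}, cannot be correct as it is stated there.

The difficult part is the sufficiency. For $q\ge p$, it follows from the scalar theorem and the positivity of $\M_S$. For $q<p$, the best earlier result known to us comes from Lacey's sparse bounds \cite{La} and limited range extrapolation \cite{AM}. These give \eqref{fs} under \eqref{range} and the further restriction
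\begin{equation}\label{knapp}
\frac{d+1}q<(d-1)\Bigl(1+\frac1p\Bigr).
\end{equation}
As $q$ decreases to $d/(d-1)$, condition \eqref{knapp} only allows $p\le d$, whereas \eqref{range} allows $p\le d^2/(d-1)$. The restriction is inherent in that method. When $q<p$, conditions \eqref{range} and \eqref{knapp} describe the interior of the region where $\sup_{1\le t\le2}|A_tf|$ maps $L^q$ to $L^p$ \cite{Sch,SS}. The full range would follow from the local smoothing conjecture for the wave equation, and for $d=2$ we do use the theorem of Guth, Wang and Zhang \cite{GWZ}. To our knowledge that conjecture is open in high dimensions (see the survey \cite{Ro}), and our proof for $d\ge3$ does not use it.

The same obstruction persists for integrable kernels. For $0<\alpha<1$, consider the maximal operator of Stein's generalized spherical means,
\[
\M^\alpha f(x)=\sup_{t>0}\int_{|y|<1}|f(x-ty)|\,(1-|y|^2)^{\alpha-1}dy.
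\]
Vector-valued bounds for generalized means were recently used by Kucharski and Kwa\'snicki \cite{KK} to study maximal Riesz transforms. We obtain the exact range.

\begin{thm}\label{gen}
Let $d\ge2$, $0<\alpha<1$ and $1<p,q<+\infty$. The operator $\M^\alpha$ satisfies \eqref{fs} if and only if
\begin{equation}\label{rangea}
p>\frac d{d-1+\alpha},\qquad q>\frac d{d-1+\alpha},\qquad \frac1q<\frac dp+\alpha.
\end{equation}
\end{thm}

For $\alpha=0$ these conditions become \eqref{range}. For $\alpha=1$ they are empty, in accordance with \cite{FS}.

Both theorems rest on the following estimate. Functions on $S$ are extended to $\R^d\setminus\{0\}$ as homogeneous functions of degree $0$, and $\partial^\gamma$ acts on this extension.

\begin{thm}\label{prune}
Let $d\ge3$ and $\eps>0$. Let $R\ge1$ be a power of $2$, let $X$ be a measurable subset of a cube of side $R$, and let $1/R\le a\le1$. There is a measurable function $b:X\times S\to[0,1]$, smooth in its second variable, such that
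\[
\int_S|\partial_\omega^\gamma(1-b(x,\omega))|\,d\sigma(\omega)\le C(d,\eps,\gamma)\,R^\eps a\,R^{|\gamma|/2}
\]
for all $x\in X$ and all multi-indices $\gamma$, and
\[
\int_X\biggl|\int_Sb(x,\omega)g(\omega)e^{i\nu x\cdot\omega}d\sigma(\omega)\biggr|^2dx\le C(d,\eps)\,R^\eps\,\frac{|X|^{1/d}}a\,\|g\|_{L^2(S)}^2
\]
for all $g\in L^2(S)$ and $1/2\le\nu\le2$.
\end{thm}

Du and Zhang \cite{DZ} obtained the bound $R^\eps|X|^{1/d}$, with $b=1$, for sets $X$ which are spread out like a Frostman measure of maximal mass. For general sets this bound is false, by Knapp's example. Theorem \ref{prune} restores it, up to the factor $1/a$, after a proportion $a$ of the directions has been removed. The removed part is small on $L^\infty(\ell^1)$, and at the critical exponent $q=d/(d-1)$ this gain compensates for the factor $1/a$.

Several ideas in the proof of Theorem \ref{prune} come from work on distance sets. Discarding heavy tubes and then applying refined decoupling is due to Guth, Iosevich, Ou and Wang \cite{GIOW}. The weighted $L^2$ form of that argument appears in the work of Carbery, Iliopoulou and Wang \cite{CIW}. Choosing scales according to the distribution of the set goes back to Keleti and Shmerkin \cite{KS}. The new point is a choice of scales which loses a single power of $a$, for every set $X$.

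The paper is organized as follows. Section \ref{s2} contains the counterexamples and the tools needed later. Theorem \ref{prune} is proved in Section \ref{s3}. In Section \ref{s4}, we deduce vector-valued bounds for averages over thin annuli, first for radii of one size and then for all radii. Theorem \ref{main} is proved in Section \ref{s5}, and Theorem \ref{gen} in Section \ref{s6}.

\section{Preliminary results}\label{s2}

We write $r'=r/(r-1)$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on $d$, on the exponents, on $\eps$, and on orders of differentiation or decay. It suffices to prove \eqref{fs} for finite sequences. To interpolate bounds for a maximal operator, we linearize it by choosing measurable radii $t_n(x)$ and use the Riesz-Thorin theorem for mixed norms \cite{BP}.

We begin with the necessary conditions. Put $\M^0=\M_S$.

\begin{pr}\label{nec}
Let $0\le\alpha<1$. If $\M^\alpha$ satisfies \eqref{fs}, then \eqref{rangea} holds.
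\end{pr}

\begin{proof}
The indicator functions below may be replaced by slightly larger continuous functions. Let $\beta=d-1+\alpha$. Radii close to $|x|$ give
\[
\M^\alpha\mathbf 1_{B(0,1)}(x)\gtrsim(1+|x|)^{-\beta},
\]
so $p\beta>d$.

Next take $f_n=\mathbf 1_{B(n,1)}$ for $n\in\mathbb Z^d$, $|n|\le R$. The right side of \eqref{fs} is $O(R^{d/p})$. The left side is at least a constant times $R^{d/p}(\sum_{|n|\le R/4}(1+|n|)^{-q\beta})^{1/q}$. Hence $q\beta>d$.

Finally take $f_n(y)=n^{-d/p}\mathbf 1_{\{n\le|y|<n+2\}}$ for $1\le n\le R$. The right side of \eqref{fs} is $O((\log R)^{1/p})$. For $|x|\le1/2$, the radius $t=n+1$ gives $\M^\alpha f_n(x)\gtrsim n^{-d/p-\alpha}$. If $1/q\ge d/p+\alpha$, the left side is therefore at least a constant times $(\log R)^{1/q}$. Since $q<p$ in this case, \eqref{fs} fails.
\end{proof}

For $\rho\ge1$, let $\Theta_\rho$ be a maximal $\frac1{10}\rho^{-1/2}$-separated subset of $S$, so that $\#\Theta_\rho\approx\rho^{(d-1)/2}$. We say that a function $u$ on $S$ \emph{has scale $\rho$} if $|\partial^\gamma u|\lesssim\rho^{|\gamma|/2}$ on $S$ for every $\gamma$. We fix a partition of unity $(\psi_\theta)_{\theta\in\Theta_\rho}$ by nonnegative functions of scale $\rho$, with $\psi_\theta$ supported within distance $\frac15\rho^{-1/2}$ of $\theta$. The orthogonal projection onto $\theta^\perp$ is denoted by $\pi_\theta$.

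\begin{lem}\label{osc}
Let $u$ have scale $\rho$ and let $1/2\le\nu\le2$. If $|z|\lesssim\rho$, then for every $j$ and every $\theta\in\Theta_\rho$,
\[
\biggl|\int_S\psi_\theta(\omega)u(\omega)e^{i\nu z\cdot\omega}d\sigma(\omega)\biggr|\lesssim\rho^{-\frac{d-1}2}\bigl(1+\rho^{-1/2}|\pi_\theta z|\bigr)^{-j}.
\]
If $|z|\ge\rho$, then $|\int_Su(\omega)e^{i\nu z\cdot\omega}d\sigma(\omega)|\lesssim|z|^{-(d-1)/2}$.
\end{lem}

\begin{proof}
Write $\omega=(1-|y|^2/\rho)^{1/2}\theta+\rho^{-1/2}y$ with $y\in\theta^\perp$. When $|z|\lesssim\rho$, the function $(z\cdot\theta)(1-|y|^2/\rho)^{1/2}$ has bounded derivatives of positive order for $|y|\le1/5$. The first integral is thus $\rho^{-(d-1)/2}$ times the Fourier transform, at $-\nu\rho^{-1/2}\pi_\theta z$, of a function supported in the unit ball and having bounded derivatives. This gives the first bound. If $|z|\ge\rho$, then $u$ also has scale $|z|$, and we sum the first bound over $\Theta_{|z|}$.
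\end{proof}

The next lemma is a version of the bush argument of \cite{Bo91}. From now on we set
\begin{equation}\label{ls}
\lambda=\frac{d+1}{2d},\qquad s=d-\frac1\lambda.
\end{equation}
Note that $s\lambda=d(1-\lambda)=(d-1)/2$.

\begin{lem}\label{bush}
Let $1\le\rho^{1/2}\le v\le\rho$, $W\ge1$ and $0<a\le1$. Let $\mu$ be a positive measure carried by a cube $Q$ of side $\rho$, with
\[
\mu(B(y,v))\le\mu_0,\qquad \mu(B(y,r))\le\mu_1(r/v)^s\qquad(y\in\R^d,\ r\ge v).
\]
For each $x\in Q$, all $\theta\in\Theta_\rho$ except a proportion $O(a\log2\rho)$ satisfy
\[
\mu\{y:|\pi_\theta(y-x)|\le Wv\}\lesssim W^{d-1}\log(2\rho)\,\mu_0^{1-\lambda}\mu_1^\lambda a^{-\lambda}.
\]
\end{lem}

\begin{proof}
Cover $Q$ by the ball $B(x,v)$, to which we assign $r=v$, and by $O(\log2\rho)$ shells $r/2\le|y-x|\le r$, where $r=2^jv\lesssim\rho$. Let $\mu_r(\theta)$ be the mass of the part of such a piece which lies in the tube. Covering this part by balls of radius $v$ gives
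\[
\mu_r(\theta)\lesssim W^{d-1}(r/v)\mu_0.
\]
Since $v/r\gtrsim\rho^{-1/2}$, a point of the piece lies in the tube for a proportion $O((Wv/r)^{d-1})$ of the $\theta$. By Markov's inequality, apart from a proportion $a$ of the $\theta$,
\[
\mu_r(\theta)\lesssim a^{-1}W^{d-1}(r/v)^{s-d+1}\mu_1.
\]
Take the geometric mean of the two bounds, with weights $1-\lambda$ and $\lambda$. The power of $r/v$ is $1+\lambda(s-d)=0$. It remains to sum over $r$.
\end{proof}

Our last tool is the refinement, given in \cite[Theorem 4.2]{GIOW}, of the decoupling theorem of Bourgain and Demeter \cite{BD}. Identify each $\theta^\perp$ with $\R^{d-1}$. A \emph{tube} is a pair $T=(\theta,k)\in\Theta_\rho\times\mathbb Z^{d-1}$, and we put
\[
|x|_T=\rho^{-1}|x\cdot\theta|+|\rho^{-1/2}\pi_\theta x-k|,\qquad WT=\{x:|x|_T\le W\}.
\]

\begin{thmRD}
Let $p_0=2(d+1)/(d-1)$. For every $\eps>0$, there is $0<\eps_1<\eps$ with the following property. Let $\rho\ge1$, $1/2\le\nu\le2$, $A>0$, and let $\mathbb T$ be a finite set of tubes. For $T=(\theta,k)\in\mathbb T$, let $f_T$ satisfy $|f_T(x)|\lesssim A(1+|x|_T)^{-j}$ for every $j$, and let its Fourier transform be supported where
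\begin{equation}\label{box}
|\pi_\theta\xi|\lesssim\rho^{-1/2},\qquad|\xi\cdot\theta-\nu|\lesssim\rho^{-1}.
\end{equation}
Let $Z$ be a union of cubes of a grid of side $\rho^{1/2}$, lying within distance $O(\rho)$ of the origin. If each of these cubes meets at most $M\ge1$ of the sets $\rho^{\eps_1}T$, then
\[
\Bigl\|\sum_{T\in\mathbb T}f_T\Bigr\|_{L^{p_0}(Z)}\lesssim\rho^\eps M^{\frac1{d+1}}A\bigl(\rho^{\frac{d+1}2}\#\mathbb T\bigr)^{1/p_0}.
\]
\end{thmRD}

In \cite{GIOW} the norms $\|f_T\|_{p_0}$ are assumed comparable. The form above follows by sorting these norms dyadically, after discarding the tubes which are far from $Z$ or whose norm is less than $\rho^{-10d}A$.

\section{Proof of Theorem \ref{prune}}\label{s3}

Fix $d\ge3$, $0<\eps<1$, $R$ and $a$ as in the theorem. Let $W=R^{\eps_1}$, with $\eps_1$ as above. We write $A\lessapprox B$ if $A\lesssim R^{C\eps}B$, with $C$ depending only on $d$. It is enough to prove the theorem with $R^{C\eps}$ in place of $R^\eps$. We may assume that $W\ge10d$, since $b=1$ works when $R$ is bounded.

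For a bounded measurable set $Y$ and a bounded function $B$ on $Y\times S$, let $\Lambda(Y,B)$ be the least constant such that
\[
\int_Y\biggl|\int_SB(x,\omega)g(\omega)e^{i\nu x\cdot\omega}d\sigma(\omega)\biggr|^2dx\le\Lambda(Y,B)\|g\|_{L^2(S)}^2
\]
for all $g$ and all $1/2\le\nu\le2$. By duality, it is also the least constant such that
\begin{equation}\label{dual}
\biggl\|\int_Yc(x)B(x,\omega)e^{i\nu x\cdot\omega}dx\biggr\|_{L^2(S)}^2\le\Lambda(Y,B)\|c\|_{L^2(Y)}^2.
\end{equation}
It is subadditive in $Y$ and invariant under translations. If $Y$ lies in a cube of side $\rho\ge1$, the Cauchy-Schwarz inequality and the classical trace inequality give
\begin{equation}\label{trace}
\Lambda(Y,1)\lesssim\min(|Y|,\rho).
\end{equation}

A \emph{cutoff of scale $\rho$ and defect $a'$} on $Y$ is a measurable function $b:Y\times S\to[0,1]$ such that, uniformly in $x$, the function $b(x,\cdot)$ has scale $\rho$ and
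\[
\int_S|\partial^\gamma_\omega(1-b(x,\omega))|\,d\sigma(\omega)\lesssim a'\rho^{|\gamma|/2}\quad\text{for every }\gamma.
\]
The basic example is
\[
b(x,\omega)=1-\sum_{\theta\in\Theta_\rho}c_\theta(x)\psi_\theta(\omega),
\]
where $0\le c_\theta(x)\le1$ and the mean of $c_\theta(x)$ over $\theta$ is at most $a'$. A cutoff of scale $\rho$ is also one of any larger scale, with the same defect. Defects add under products, because $1-b_1b_2=(1-b_1)+b_1(1-b_2)$. Our cutoffs will be products of at most two basic ones, so the implicit constants remain uniform.

We need two lemmas. The first passes from small cubes to a larger one, when the small cubes are not concentrated.

\begin{lem}\label{step}
Let $v,\rho$ be powers of $2$ with $1\le\rho^{1/2}\le v\le\rho\le R$. Let $Y$ lie in a dyadic cube of side $\rho$, and let $\mathcal P$ be the set of dyadic cubes of side $v$ which meet $Y$. Suppose that each dyadic cube of side $r\in[v,\rho]$ contains at most $2(r/v)^s$ members of $\mathcal P$. If $b'$ is a cutoff on $Y$ of scale $\rho$ and defect $\lessapprox a$, then there is another such cutoff $b$ with
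\[
\Lambda(Y,b)\lessapprox a^{-\lambda}\max_{P\in\mathcal P}\Lambda(Y\cap P,b')+1.
\]
\end{lem}

\begin{proof}
Let $y_P$ be the center of $P$. For $\theta\in\Theta_\rho$, write $P\sim_\theta P'$ if $|\pi_\theta(y_P-y_{P'})|\le Wv$. Apply Lemma \ref{bush} to the counting measure on the centers, for which $\mu_0,\mu_1\lesssim1$. We obtain a number $H\lessapprox a^{-\lambda}$ such that, for each $P$, the set
\[
G(P)=\{\theta\in\Theta_\rho:\#\{P':P'\sim_\theta P\}\le H\}
\]
omits a proportion $\lessapprox a$ of $\Theta_\rho$. For $x\in Y\cap P$, put
\[
b(x,\omega)=b'(x,\omega)\sum_{\theta\in G(P)}\psi_\theta(\omega).
\]
This cutoff has the required scale and defect.

Given $c\in L^2(Y)$, let $F_P(\omega)=\int_{Y\cap P}c(x)b'(x,\omega)e^{i\nu x\cdot\omega}dx$. The supports of the $\psi_\theta$ have bounded overlap, so the left side of \eqref{dual}, for $B=b$, is at most a constant times
\[
\sum_\theta\ \sum_{P,P':\ \theta\in G(P)\cap G(P')}|\langle\psi_\theta F_P,\psi_\theta F_{P'}\rangle|.
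\]
The terms with $P\sim_\theta P'$ contribute at most
\[
H\sum_\theta\sum_P\|\psi_\theta F_P\|_2^2\le H\sum_P\|F_P\|_2^2\le H\max_P\Lambda(Y\cap P,b')\,\|c\|_2^2.
\]
For the other terms, $|\pi_\theta(x-x')|\ge W\rho^{1/2}/2$ whenever $x\in P$ and $x'\in P'$. By Lemma \ref{osc}, their total is $O(W^{-j}\|c\|_1^2)$ for every $j$. This is $O(\|c\|_2^2)$, since $|Y|\le R^d$.
\end{proof}

The second lemma treats a set which is spread out in its cube, down to the square root of the side.

\begin{lem}\label{base}
Let $\rho\in[1,R]$ be a power of $2$, let $N\ge1$, and let $Y$ lie in a dyadic cube of side $\rho$. Suppose that $|Y\cap Q|\le N(r/\rho)^s$ for each dyadic cube $Q$ of side $r\in[\rho^{1/2},\rho]$. Then there is a cutoff $b$ on $Y$, of scale $\rho$ and defect $\lessapprox a$, with
\[
\Lambda(Y,b)\lessapprox(N/a)^{1/d}.
\]
\end{lem}

\begin{proof}
Lebesgue measure on $Y$ satisfies the hypotheses of Lemma \ref{bush} with $v=\rho^{1/2}$, $\mu_0\approx\rho^{d/2}$ and $\mu_1\approx N\rho^{-s/2}$. By \eqref{ls}, $\mu_0^{1-\lambda}\mu_1^\lambda\approx N^\lambda$. So there is $H\lessapprox(N/a)^\lambda$ such that, for each $x\in Y$,
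\begin{equation}\label{good}
|\{y\in Y:|\pi_\theta(y-x)|\le3W\rho^{1/2}\}|\le H
\end{equation}
for all $\theta\in\Theta_\rho$ except a proportion $\lessapprox a$. We now translate the center of the cube to the origin.

\emph{The cutoff.} Choose a nonnegative Schwartz function $\eta$ on $\R^{d-1}$, with Fourier transform supported in the unit ball and with $\sum_k\eta(\cdot-k)=1$. For $T=(\theta,k)$, set $\eta_T(x)=\eta(\rho^{-1/2}\pi_\theta x-k)$. Call $T$ \emph{light} if $|Y\cap2WT|\le H$, and define
\[
b(x,\omega)=\sum_{T=(\theta,k)\text{ light}}\eta_T(x)\psi_\theta(\omega).
\]
Then $1-b=\sum_\theta c_\theta(x)\psi_\theta$ with $0\le c_\theta\le1$. If \eqref{good} holds for $x$ and $\theta$, every tube $T=(\theta,k)$ with $x\in WT$ is light. In that case $c_\theta(x)\lesssim W^{-j}$ for every $j$, so $c_\theta(x)\lesssim1/R\le a$. Hence $b$ has defect $\lessapprox a$.

\emph{Wave packets.} Let $\|g\|_2=1$. Let $\zeta(x)=\zeta_0(x/\rho)$, where $\zeta_0$ is a Schwartz function with compactly supported Fourier transform and $|\zeta_0|\ge1$ on $[-1,1]^d$. Put
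\[
G_\theta(x)=\zeta(x)\int_S\psi_\theta(\omega)g(\omega)e^{i\nu x\cdot\omega}d\sigma(\omega),\qquad f_T=\zeta\,\eta_TG_\theta.
\]
It suffices to bound $\int_Y|\sum_{T\text{ light}}f_T|^2$. Both $G_\theta$ and $f_T$ have Fourier support in a box \eqref{box}, and $\|G_\theta\|_2^2\lesssim\rho\|\psi_\theta g\|_2^2$ by \eqref{trace}. Let
\[
A_T=\sup_x|G_\theta(x)|(1+|x|_T)^{-d}.
\]
Then $|f_T(x)|\lesssim A_T(1+|x|_T)^{-j}$ for every $j$. Write $G_\theta$ as its convolution with a kernel adapted to the dual of the box \eqref{box}. The Cauchy-Schwarz inequality gives
\[
A_T^2\lesssim\rho^{-\frac{d+1}2}\int|G_\theta(y)|^2(1+|y|_T)^{-2d}dy.
\]
Summing over $k$ and $\theta$, we get
\begin{equation}\label{energy}
\sum_TA_T^2\lesssim\rho^{-\frac{d-1}2}.
\end{equation}

\emph{Decoupling.} The tubes with $A_T\le R^{-10d}$ contribute $O(1)$ to the integral. Split the other light tubes into $O(\log R)$ families $\mathbb T$, on each of which $A\le A_T<2A$. Fix one family and put $f=\sum_{T\in\mathbb T}f_T$. Sort the cubes of a grid of side $\rho^{1/2}$ which meet $Y$ by the number of sets $WT$, $T\in\mathbb T$, that they meet. If this number is zero, $f$ is $O(R^{-10d})$ on the cube. Otherwise it lies in one of $O(\log R)$ intervals $[M,2M)$. Let $Z$ be the union of the cubes corresponding to one such $M$.

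A grid cube which meets $WT$ is contained in $2WT$. Since the tubes are light,
\[
M\,|Y\cap Z|\le\sum_{T\in\mathbb T}|Y\cap2WT|\le H\,\#\mathbb T.
\]
We have $1-2/p_0=2/(d+1)$. H\"older's inequality, refined decoupling and \eqref{energy} now yield
\begin{align*}
\int_{Y\cap Z}|f|^2&\lessapprox\Bigl(\frac{H\,\#\mathbb T}M\Bigr)^{\frac2{d+1}}M^{\frac2{d+1}}A^2\bigl(\rho^{\frac{d+1}2}\#\mathbb T\bigr)^{\frac{d-1}{d+1}}\\
&=H^{\frac2{d+1}}\rho^{\frac{d-1}2}A^2\,\#\mathbb T\lesssim H^{\frac2{d+1}}.
\end{align*}
Since $2\lambda/(d+1)=1/d$, summing over $A$ and $M$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prune}]
We may assume that $X\subset[0,R)^d$. Let $N=|X|$. If $N^{1-1/d}\le1/a$, then $b=1$ works, by \eqref{trace}. Otherwise $N>1$, and we let $U\ge1$ be the largest power of $2$ such that
\begin{equation}\label{U}
U\le\min\bigl(R,\ N^{\frac2d}a^{\frac2{d-1}}\bigr).
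\end{equation}

\emph{Step 1: choice of two scales.} For $x\in X$ and dyadic $r\ge1$, let $n(x,r)$ be the measure of the part of $X$ in the dyadic cube of side $r$ containing $x$. The points with $n(x,1)<R^{-d}$ form a set $X_0$ of measure at most $1$. We put $b=1$ there, so that $\Lambda(X_0,b)\lesssim1$.

For the other points, let $r_1(x)$ maximize $r^{-s}n(x,r)$ among dyadic $r\in[U^{1/2},U]$. Then let $r_2(x)$ maximize the same quantity among dyadic $r\in[r_1(x)^{1/2},r_1(x)]$. In both cases we take the largest maximizer. It follows that
\[
r_2(x)=r_1(x)\qquad\text{or}\qquad r_2(x)<U^{1/2}.
\]
Split $X\setminus X_0$ into $O((\log R)^4)$ classes, on each of which $r_1$, $r_2$, $\lfloor\log_2n(x,r_1)\rfloor$ and $\lfloor\log_2n(x,r_2)\rfloor$ are constant. Let $Y$ be the part of one class in one dyadic cube of side $U$.

Suppose that a dyadic cube $Q$ of side $r\in[r_1,U]$ contains a point $x\in Y$. By the choice of $r_1$,
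\[
|X\cap Q|\le(r/r_1)^sn(x,r_1).
\]
Each dyadic cube of side $r_1$ which meets $Y$ contains a part of $X$ of measure at least $n(x,r_1)/2$. So $Q$ contains at most $2(r/r_1)^s$ such cubes, and Lemma \ref{step} applies to $Y$ with $(\rho,v)=(U,r_1)$. For the same reason it applies with $(\rho,v)=(r_1,r_2)$ to $Y\cap P$, for each dyadic cube $P$ of side $r_1$.

\emph{Step 2: the estimate on $Y$.} We construct a cutoff $b$ on $Y$, of scale $U$ and defect $\lessapprox a$, with
\begin{equation}\label{onY}
\Lambda(Y,b)\lessapprox N^{1/d}/a.
\end{equation}

Suppose first that $r_2=r_1$. Then $n(x,r)\le N(r/r_1)^s$ for $x\in Y$ and dyadic $r\in[r_1^{1/2},r_1]$. We apply Lemma \ref{base} to each $Y\cap P$, with $\rho=r_1$, and then Lemma \ref{step} to $Y$. This gives
\[
\Lambda(Y,b)\lessapprox N^{1/d}a^{-\lambda-1/d}.
\]
Since $\lambda+1/d=(d+3)/(2d)\le1$ for $d\ge3$, we obtain \eqref{onY}.

Suppose next that $r_2<U^{1/2}$. We start from the cutoff $1$ on the cubes of side $r_2$, use \eqref{trace}, and apply Lemma \ref{step} twice. With \eqref{U}, this gives
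\[
\Lambda(Y,b)\lessapprox a^{-2\lambda}U^{1/2}\le N^{1/d}a^{-1-\frac1d+\frac1{d-1}}\le N^{1/d}/a.
\]

\emph{Step 3: distant cubes.} We have now defined a cutoff $b$ on $X$ of scale $U$ and defect $\lessapprox a$. By subadditivity, $\Lambda(X\cap Q,b)\lessapprox N^{1/d}/a$ for each dyadic cube $Q$ of side $U$. If $U=R$, the proof is complete.

Otherwise $U\approx N^{2/d}a^{2/(d-1)}$. Split the integral in \eqref{dual} according to the cubes $Q$ and expand the square. Equal or adjacent cubes contribute $\lessapprox N^{1/d}a^{-1}\|c\|_2^2$, by the Cauchy-Schwarz inequality. Points in the other pairs of cubes are at distance at least $U$. By the second part of Lemma \ref{osc}, those pairs contribute at most a constant times
\[
U^{-\frac{d-1}2}\|c\|_1^2\le NU^{-\frac{d-1}2}\|c\|_2^2\lesssim N^{1/d}a^{-1}\|c\|_2^2.\qedhere
\]
\end{proof}

\section{Vector-valued inequalities for averages over annuli}\label{s4}

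For $0<\delta\le1$ and $r>0$, define
\[
\A_{\delta,r}f(x)=\sup_{r\le t\le2r}\frac1{\delta r^d}\int_{||y|-t|\le\delta r}|f(x-y)|\,dy,\qquad\A_\delta f=\sup_{k\in\mathbb Z}\A_{\delta,2^k}f.
\]
In this section, $\delta=2^{-l}$ with $l$ a nonnegative integer. We shall bound $\A_\delta$ in terms of the exponent
\[
e(p,q)=\max\Bigl(0,\ 1-\frac d{p'},\ 1-\frac d{q'},\ \frac1q-\frac dp\Bigr).
\]

The multiplier of $A_t$ is $m(t|\xi|)$, where for $r\ge1/2$
\begin{equation}\label{bessel}
m(r)=\sum_\pm e^{\pm ir}m_\pm(r),\qquad|m_\pm^{(j)}(r)|\lesssim r^{-\frac{d-1}2-j}.
\end{equation}
Fix a smooth function $\chi$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}\chi(2^{-j}r)=1$ for $r>0$. For $j\ge1$, let $P_j$ have the multiplier $\chi(2^{-j}|\xi|)$, and let $P_0=I-\sum_{j\ge1}P_j$.

\subsection*{The critical pair of exponents}
Let $R\ge2$ be a power of $2$. For a bounded function $B$ on $X\times S$, put
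\[
U_Bf(x,t)=(2\pi)^{-d}\int e^{ix\cdot\xi}m(t|\xi|)\chi(|\xi|)B(x,\xi/|\xi|)\hat f(\xi)\,d\xi,
\]
and $U_B^*f(x)=\sup_{R\le t\le2R}|U_Bf(x,t)|$.

\begin{lem}\label{two}
We have
\[
\|(U_B^*f_n)\|_{L^2(X;\ell^2)}^2\lesssim R^{1-d}\Lambda(X,B)\|(f_n)\|_{L^2(\R^d;\ell^2)}^2.
\]
If $\int_S|\partial^\gamma_\omega B(x,\omega)|\,d\sigma(\omega)\le aR^{|\gamma|/2}$ for all $x\in X$ and $|\gamma|\le d+1$, then
\[
\|(U_B^*f_n)\|_{L^\infty(X;\ell^1)}\lesssim Ra\,\|(f_n)\|_{L^\infty(\R^d;\ell^1)}.
\]
\end{lem}

\begin{proof}
Polar coordinates, \eqref{bessel} and the Cauchy-Schwarz inequality give
\[
U_B^*f(x)^2\lesssim R^{1-d}\int_{1/2}^2\biggl|\int_SB(x,\omega)\hat f(\nu\omega)e^{i\nu x\cdot\omega}d\sigma(\omega)\biggr|^2d\nu.
\]
Integrating over $X$ and using Plancherel's theorem, we obtain the first bound.

For the second, write $U_Bf(x,t)=\int K_{x,t}(x-y)f(y)\,dy$. It suffices to show that
\begin{equation}\label{ker}
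\int\sup_{R\le t\le2R}|K_{x,t}(z)|\,dz\lesssim Ra.
\end{equation}
Following \cite{SSS}, we insert $\psi_\theta$, $\theta\in\Theta_R$, and use the coordinates $\xi=\xi_1\theta+R^{-1/2}y$ with $y\in\theta^\perp$. On the support we have $\xi_1\approx1$ and $|y|\lesssim1$, and $t(|\xi|-\xi_1)$ has bounded derivatives in $(\xi_1,y)$. By homogeneity, $B$ and $\psi_\theta$ are evaluated at $\theta+R^{-1/2}y/\xi_1$. Integrating by parts $d+1$ times, we bound the piece of $K_{x,t}(z)$ corresponding to $\theta$ by a constant times
\[
R^{-\frac{d-1}2}a_\theta\sum_\pm\bigl(1+|z\cdot\theta\pm t|+R^{-1/2}|\pi_\theta z|\bigr)^{-d-1},
\]
where
\[
a_\theta=\sum_{|\gamma|\le d+1}R^{-|\gamma|/2}\int_{\operatorname{supp}\psi_\theta}|\partial^\gamma_\omega B(x,\omega)|\,d\sigma(\omega).
\]
The supremum of this bound over $t$ has integral $O(Ra_\theta)$. Since $\sum_\theta a_\theta\lesssim a$, this proves \eqref{ker}.
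\end{proof}

\begin{pr}\label{corner}
Let $d\ge2$, $q=d/(d-1)$ and $p=dq$. For every $\eps>0$, the norm of $\A_{\delta,1}$ on $L^p(\R^d;\ell^q)$ is $O(\delta^{-\eps})$.
\end{pr}

\begin{proof}
The value of $\eps$ may change from line to line. Choose a nonnegative Schwartz function $\varphi$, with $\varphi\ge1$ on $B(0,2)$ and $\hat\varphi$ compactly supported. Let $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$. Then
\begin{equation}\label{LP}
\A_{\delta,1}f\lesssim\sup_{1\le t\le2}A_t(|f|*\varphi_\delta)\le\sum_{0\le j\le l+O(1)}\ \sup_{1\le t\le2}|A_tP_j(|f|*\varphi_\delta)|.
\end{equation}
The term $j=0$ is dominated by the convolution of $|f|$ with $C(1+|x|)^{-d-1}$, and causes no difficulty.

\emph{The case $d\ge3$.} Let $Q$ be a cube of side $R=2^j$ and let $X\subset Q$ be measurable. Put $b_0=0$ and $b_j=1$. For $0<i<j$, let $b_i$ be given by Theorem \ref{prune} with $a=2^{-i}$. In view of \eqref{trace}, $b_0$ and $b_j$ also satisfy the conclusions of that theorem, with $a=1$ and $a=1/R$. The functions $B_i=b_{i+1}-b_i$ add up to $1$. By Lemma \ref{two}, with $a=2^{-i}$, the operator $U^*_{B_i}$ has the bounds
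\begin{align*}
L^\infty(\R^d;\ell^1)\to L^\infty(X;\ell^1):&\quad O(R^{1+\eps}a),\\
L^2(\R^d;\ell^2)\to L^2(X;\ell^2):&\quad O\bigl((R^{1-d+\eps}|X|^{1/d}/a)^{1/2}\bigr).
\end{align*}
Interpolation, with weight $2/d$ on the second, gives the bound
\[
L^d(\R^d;\ell^q)\to L^d(X;\ell^q):\quad O\bigl(R^{-\frac1d+\eps}|X|^{1/d^2}a^{1-\frac3d}\bigr).
\]
The power of $a$ is nonnegative. Summing over $i$ therefore costs at most a factor $\log R$.

Normalize $\|(f_n)\|_{L^d(\R^d;\ell^q)}=1$ and let $F(x)=\|(U_1^*f_n(x))\|_{\ell^q}$. Take $X=\{x\in Q:F(x)>h\}$. Since $1/d-1/d^2=1/p$, we get
\[
h\,|\{x\in Q:F(x)>h\}|^{1/p}\lesssim R^{-\frac1d+\eps}.
\]
For $B=1$ the kernel is bounded and satisfies \eqref{ker} with $a=1$, so $F\lesssim R$. The set where $F\le1/R$ contributes at most $R^{d/p-1}=R^{-1/d}$ to $\|F\|_{L^p(Q)}$. Only $O(\log R)$ dyadic levels remain, whence $\|F\|_{L^p(Q)}\lesssim R^{-1/d+\eps}$.

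Rescaling by $R$ multiplies the operator norm by $R^{1-d/p}=R^{1/d}$. Thus, for each unit cube $Q$, the operator $f\mapsto\sup_{1\le t\le2}|A_tP_jf|$ maps $L^d(\R^d;\ell^q)$ to $L^p(Q;\ell^q)$ with norm $O(2^{j\eps})$. By \eqref{LP}, $\A_{\delta,1}$ does so with norm $O(\delta^{-\eps})$. Now $\A_{\delta,1}f$ on $Q$ depends only on the values of $f$ on $7Q$, and $d\le p$. Hence
\[
\|(\A_{\delta,1}f_n)\|_{L^p(Q;\ell^q)}\lesssim\delta^{-\eps}\|(f_n)\|_{L^p(7Q;\ell^q)}.
\]
We raise this to the power $p$ and sum over a grid of unit cubes.

\emph{The case $d=2$.} Here $p=4$ and $q=2$. The local smoothing theorem of \cite{GWZ} states that
\[
\|e^{it\sqrt{-\Delta}}P_jf\|_{L^4(\R^2\times[1,2])}\lesssim2^{j\eps}\|f\|_4.
\]
By \eqref{bessel}, the operators $f\mapsto A_tP_jf$ and $f\mapsto2^{-j}\partial_tA_tP_jf$ then have norm $O(2^{-j/2+j\eps})$ between the same spaces. By the Marcinkiewicz-Zygmund theorem, the same bounds hold for $\ell^2$-valued functions. For $F_n(x,t)=A_tP_jf_n(x)$, we have
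\[
\sum_n\sup_{1\le t\le2}|F_n|^2\lesssim2^j\int_1^2\sum_n\bigl(|F_n|^2+|2^{-j}\partial_tF_n|^2\bigr)dt.
\]
The $L^2(\R^2)$ norm of the right side is $O(2^{2j\eps}\|(f_n)\|^2_{L^4(\R^2;\ell^2)})$. We conclude with \eqref{LP}.
\end{proof}

\subsection*{All exponents and all radii}
To sum over the radii we use a telescoping argument, in the spirit of the localization principle of Naor and Tao \cite{NT}.

\begin{lem}\label{glob}
Let $1<q\le p<+\infty$ and $\delta=2^{-l}$ with $l\ge2$. Suppose that $\A_{4\delta,1}$ has norm at most $K\ge1$, both on $L^q(\R^d)$ and on $L^p(\R^d;\ell^q)$. Then the norm of $\A_\delta$ on $L^p(\R^d;\ell^q)$ is $O(l^2K)$.
\end{lem}

\begin{proof}
For $g\ge0$, let $E_kg(x)$ be the supremum of the averages of $g$ over the balls $B(x,r)$ with $r\ge2^k$, and put $D_kg=E_{k-l}g-E_kg$. Then
\begin{equation}\label{tel}
E_kg\le\M g,\qquad D_kg\ge0,\qquad\sum_kD_kg\le l\,\M g.
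\end{equation}
Moreover, $E_kg(y)\approx E_kg(x)$ whenever $|x-y|\lesssim2^k$.

We may assume that $f_n\ge0$. Averaging over balls of radius $2^k\delta$ shows that
\[
\A_{\delta,2^k}f_n\lesssim\A_{2\delta,2^k}(E_{k-l}f_n)\lesssim\M f_n+\A_{2\delta,2^k}(D_kf_n).
\]
Put $G_k=\sum_n(D_kf_n)^q$ and $G=\sum_n(\M f_n)^q$. By \eqref{tel}, $\sum_kG_k\le l^qG$. By the Fefferman-Stein inequality for $\M$, it is enough to show that
\[
I:=\sum_{k,n}\int\bigl(\A_{2\delta,2^k}(D_kf_n)\bigr)^qw\lesssim l^{q+1}K^q\|G\|_u,
\]
where $u=p/q$, $w\ge0$ and $\|w\|_{u'}=1$.

If $|x-x'|\le2^k\delta$, then $\A_{2\delta,2^k}g(x)\le2\A_{4\delta,2^k}g(x')$. We may therefore average $w$ over balls of radius $2^k\delta$, and obtain
\[
I\lesssim\sum_{k,n}\int\bigl(\A_{4\delta,2^k}(D_kf_n)\bigr)^q(E_kw+D_kw).
\]
By dilation, the hypotheses hold for each $\A_{4\delta,2^k}$. For the term with $E_kw$, we use the $L^q$ bound on each cube of side $2^k$, near which $E_kw$ is essentially constant. For the term with $D_kw$, we use H\"older's inequality and the $L^p(\R^d;\ell^q)$ bound. This gives
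\[
I\lesssim K^q\sum_k\int G_k\,\M w+K^q\sum_k\|G_k\|_u\|D_kw\|_{u'}.
\]
The first sum is $O(l^q\|G\|_u)$. All the functions are nonnegative, so H\"older's inequality in $k$ bounds the second sum by $\|\sum_kG_k\|_u\|\sum_kD_kw\|_{u'}$. This is $O(l^{q+1}\|G\|_u)$, by \eqref{tel}.
\end{proof}

\begin{pr}\label{ann}
Let $d\ge2$, $1<p,q<+\infty$ and $\eps>0$. The norm of $\A_\delta$ on $L^p(\R^d;\ell^q)$ is $O(\delta^{-e(p,q)-\eps})$.
\end{pr}

\begin{proof}
We first consider $\A_{\delta,1}$, in the triangle $0\le1/p\le1/q\le1$. Let $\kappa=(d-1)/d$. At five points $(1/p,1/q)$, we know the bound $O(\delta^{-e(p,q)-\eps})$.
\begin{itemize}
\item At $(0,0)$, where $e=0$, it is trivial.
\item At $(0,1)$ and $(1,1)$, where $e=1$, it follows from $\A_{\delta,1}f\le\delta^{-1}|f|*\mathbf 1_{B(0,3)}$.
\item At $(\kappa,\kappa)$, where $e=0$, we use $\A_{\delta,1}f\lesssim\M_S|f|$ and interpolate the spherical maximal theorem with the bound at $(1,1)$.
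\item At $(\kappa/d,\kappa)$, where $e=0$, it is Proposition \ref{corner}.
\end{itemize}
The triangle is the union of three convex polygons with vertices among these points. On them, $e$ equals $0$, $1/q-d/p$ and $1-d/q'$ respectively. Interpolation thus gives the bound for $\A_{\delta,1}$ throughout the triangle.

For $q\le p$ we have $e(q,q)\le e(p,q)$, and the proposition follows from Lemma \ref{glob}. (If $l\le1$, simply use $\A_\delta f\lesssim\M f$.) For $q>p$ we have $e(p,q)=e(p,p)$. Since $\sup_n\A_\delta f_n\le\A_\delta(\sup_n|f_n|)$, the scalar bound holds both on $L^p(\R^d;\ell^\infty)$ and on $L^p(\R^d;\ell^p)$, and we interpolate.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

The necessity of \eqref{range} is the case $\alpha=0$ of Proposition \ref{nec}.

\emph{Sufficiency.} Assume \eqref{range}. For $l\ge1$, let $M_l$ be the maximal operator of the multipliers $m(t|\xi|)\chi(2^{-l}t|\xi|)$, $t>0$. As in \cite[Section 3]{DK},
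\[
\M_Sf\lesssim\M f+\sum_{l\ge1}M_lf.
\]
The kernel of the $l$-th multiplier at $t=1$ is the convolution of $\sigma$ with $2^{ld}\Psi(2^l\cdot)$, for a fixed Schwartz function $\Psi$. It is therefore $O(2^l(1+2^l||y|-1|)^{-d-2})$. Splitting according to the distance to the sphere, we get
\[
M_lf\lesssim\M f+\sum_{j=0}^l2^{-j}\A_{2^{j-l}}f.
\]
The function $e$ vanishes on the range \eqref{range}. By Proposition \ref{ann}, for every pair $(p_1,q_1)$ in that range and every $\eps>0$, the norm of $M_l$ on $L^{p_1}(\R^d;\ell^{q_1})$ is $O(2^{l\eps})$.

On the other hand, the norm of $M_l$ on $L^r(\R^d)$, and hence on $L^r(\R^d;\ell^r)$, is $O(2^{-cl})$ for some $c>0$. This holds with $r=2$ if $d\ge3$ \cite[Proposition 3]{DK}, and with $r=4$ if $d=2$ \cite{Bo86,MSS}. Since the range \eqref{range} is open, we can choose $(p_1,q_1)$ in it and $0<\tau<1$ with
\[
\Bigl(\frac1p,\frac1q\Bigr)=\tau\Bigl(\frac1r,\frac1r\Bigr)+(1-\tau)\Bigl(\frac1{p_1},\frac1{q_1}\Bigr).
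\]
The norm of $M_l$ on $L^p(\R^d;\ell^q)$ is then $O(2^{-(c\tau-\eps)l})$. This is summable for small $\eps$, and \eqref{fs} follows.

\emph{Independence of the dimension.} We use Stein's method of descent \cite{SSt,DK}. Condition \eqref{range} means that
\[
d>\max(p',q',p/q).
\]
Let $d_0\ge2$ be the least integer with this property, and let $d\ge d_0$. For $O$ in the orthogonal group $\mathcal O(d)$, let $\M_S^O$ be the maximal operator of the averages over the dilates of the sphere $O(S^{d_0-1}\times\{0\})$. It acts as the $d_0$-dimensional spherical maximal operator on each translate of $O(\R^{d_0}\times\{0\})$. By Fubini's theorem, it satisfies \eqref{fs} on $\R^d$ with the constant already obtained in dimension $d_0$.

The average over $O$ of the normalized measures on these spheres is invariant under rotations, so it equals $\sigma$. Hence
\[
\M_Sf\le\int_{\mathcal O(d)}\M_S^Of\,dO.
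\]
By Minkowski's inequality, $\M_S$ satisfies \eqref{fs} with that same constant, which depends only on $p$ and $q$.\qed

\section{Application to the generalized spherical means}\label{s6}

\begin{proof}[Proof of Theorem \ref{gen}]
The necessity is contained in Proposition \ref{nec}. For the sufficiency, note that $(1-|y|^2)^{\alpha-1}\approx2^{l(1-\alpha)}$ on the shell $2^{-l-1}\le1-|y|\le2^{-l}$. Consequently,
\[
\M^\alpha f\lesssim\M f+\sum_{l\ge0}2^{-l\alpha}\A_{2^{-l}}f.
\]
Since $\alpha>0$, condition \eqref{rangea} is equivalent to $e(p,q)<\alpha$. By Proposition \ref{ann}, with $\eps<\alpha-e(p,q)$, the norms on $L^p(\R^d;\ell^q)$ of the terms of this series are summable.
\end{proof}

\end{document}
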